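\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\overline B}

\title[Mean curvature of disconnected boundaries]{Mean curvature of disconnected boundaries of manifolds with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in all dimensions a conjecture of Gromov: if a complete manifold with non-negative Ricci curvature has disconnected boundary of mean curvature at least $-\mu$, then no boundary component has mean curvature at least $\mu+\eps$ with $\eps>0$. No compactness or bounded geometry is assumed. The proof rests on a local radius bound, which also gives the sharp inequality for every lower bound of the Ricci curvature.
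\end{abstract}

\maketitle

\section{Introduction}
The following problem is Conjecture 3 in \cite[\S 3]{Gro19}.

\begin{conjecture}[Gromov \cite{Gro19}]\label{conj}
Let $X$ be a complete connected Riemannian manifold with $\Ric\geq0$, whose boundary is disconnected and has mean curvature $H\geq-\mu$. Then, for $\eps>0$, no component of $\partial X$ has $H\geq\mu+\eps$.
\end{conjecture}

Our convention is that the boundary of the unit ball in $\mathbb R^n$ has $H=n-1$. By a \emph{band} we mean a connected Riemannian manifold $X$ of dimension $n\geq2$ whose smooth boundary is split as $\partial X=Y_1\sqcup Y_2$, where each $Y_i$ is a non-empty union of components. Distances are measured by paths in $X$, and $X$ is \emph{complete} if its closed balls are compact. We write
\[ d_i=\dist(\cdot,Y_i),\qquad \ell=d_1+d_2, \]
and call $\ell(x)$ the \emph{width at $x$}. It is positive, but its infimum $\dist(Y_1,Y_2)$ may be zero. Given constants $K,h_1,h_2$, let $\lambda_i$ be the maximal solution of
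\begin{equation}\label{eq:riccati}
\lambda_i'=\frac{\lambda_i^2}{n-1}+K,\qquad \lambda_i(0)=h_i .
\end{equation}

\begin{theorem}\label{thm:main}
Let $X^n$ be a complete (possibly non-compact) band with $\Ric\geq K$ and $H\geq h_i$ on $Y_i$. Put $D=\dist(Y_1,Y_2)\geq0$. Then $\lambda_1,\lambda_2$ are defined on $[0,D/2]$ and
\[ \lambda_1(D/2)+\lambda_2(D/2)\leq0 . \]
In particular, $h_1+h_2\leq0$ when $K=0$, so Conjecture \ref{conj} is true.
\end{theorem}

Equality holds for the region between two concentric spheres in a space form. The difficult case is $D=0$, and it follows from a radius bound which does not require completeness.

\begin{theorem}\label{thm:radius}
There exists $\beta=\beta(n)>0$, and for every $\eps\in(0,1]$ there exist $\delta_0,C_0>0$ depending only on $n$ and $\eps$, with the following property. Let $X^n$ be a band with $H\geq h_i$ on $Y_i$, where
\begin{equation}\label{eq:gap}
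|h_1|\leq1,\qquad |h_2|\leq1,\qquad h_1+h_2\geq\eps .
\end{equation}
Let $p\in X$, and assume one of the following:
\begin{enumerate}
\item[(i)] $\Ric\geq-1$ and $\ell(p)\leq\delta_0$;
\item[(ii)] $\Ric\geq0$ and $\ell(p)\leq n$.
\end{enumerate}
If the closed ball $\cB(p,R)$ is compact, then $R\leq C_0\,\ell(p)^\beta$.
\end{theorem}

We do not determine the best exponent. A thin Euclidean lens with its rim removed shows that it is at most $1/2$. The uniform gap $\eps$ in Conjecture \ref{conj} cannot be traded for strict inequalities, even if the Ricci curvature is uniformly positive.

\begin{example}\label{ex}
Let $n\geq5$, $0\leq\mu\leq\frac14$ and $\gamma=\frac{31}{16(n-3)}$. On $\mathbb R\times\mathbb H^2\times S^{n-3}$ take
\[ g=dt^2+e^{\mu t-2t^2}g_{\mathbb H^2}+\tfrac14e^{2\gamma t^2}g_{S^{n-3}} . \]
At $t=0$ the Ricci eigenvalues are $\frac18-\frac{\mu^2}2$, $1-\frac{\mu^2}2$ and $4(n-4)-2\gamma$. Hence $\Ric\geq\frac1{20}$ for small $|t|$. The slices have mean curvature $\mu-t/8$, so a graph $t=u$ has mean curvature $\mu-\Delta u-u/8$, up to an error quadratic in the $2$-jet of $u$. Let $f=(\cosh\rho)^{-1/2}$, where $\rho$ is the distance to a point of $\mathbb H^2$. Then $-\Delta f\geq f/4$ and $|\nabla f|+|\nabla^2f|\leq Cf$. For small $s>0$, the complete band $\{|t|\leq sf\}$ therefore has $H>\mu$ on one boundary component and $H>-\mu$ on the other. Note that the slice $t=0$ is a complete non-compact stable hypersurface of constant mean curvature $\mu$.
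\end{example}

When a shortest geodesic from $Y_1$ to $Y_2$ exists, Theorem \ref{thm:main} comes from its second variation, as in Frankel \cite{Fra66} and Lawson \cite{Law70}. This covers the case where one $Y_i$ is compact; see Ichida \cite{Ich81}, Kasue \cite{Kas83} and Croke--Kleiner \cite{CK92}. Otherwise one needs a maximum principle at infinity. Such principles were proved for minimal and constant mean curvature surfaces in $\mathbb R^3$ by Meeks--Rosenberg \cite{MR08} and Ros--Rosenberg \cite{RR10}, and in Riemannian manifolds under additional curvature hypotheses by Gama--de Lira--Mari--de Medeiros \cite{GLMM22}. Recently Ge \cite{Ge26} settled the case of Conjecture \ref{conj} in which $X$ is a domain in $\mathbb R^n$ and $\mu=0$, which is Conjecture 1 in \cite[\S 3]{Gro19}. Xue \cite{Xue26} obtained a related Frankel type theorem in Euclidean and hyperbolic spaces. For $n=3$, Conjecture \ref{conj} can be read off from the proof of the radius bound of Wang--Zhu \cite[Theorem 2.2]{WZ21}. We know of no earlier proof under the Ricci hypothesis alone for $n\geq4$.

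\subsection*{Challenges and ideas}
In dimension three, Wang--Zhu argue as follows. Two hypersurfaces with suitably ordered mean curvatures are barriers for a minimizing problem. If they extend far enough, the minimizer trapped between them is free to move, and its stability contradicts $\Ric\geq0$. Their minimizer is a constant mean curvature surface, which is confined by the radius estimate of Schoen--Yau \cite{SY83}. Example \ref{ex} shows that no such estimate holds in our setting when $n\geq5$. Our argument is similar in outline but uses a different minimizer.

The first candidate is a single point which minimizes $\ell$ plus a small multiple of a squared distance, as in the maximum principle of Omori and Yau \cite{Yau75}. However, shortest paths may run along $\partial X$, and then Laplacian comparison fails. At a point of width $w$ it is available only on a ball of radius about $w$. This gives a drop in width of order $w^2$ over a distance of order $w$. So the width decays exponentially, which is no contradiction.

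To go further, we minimize over chains of $k$ points, where $k$ is a small negative power of $w$. The second variation is then shared among $k$ short links. A potential pushes the chain away from the two barriers, but it has to be weak, or it would use up the gap in mean curvature. The main point is that a weak potential suffices. If the width does not drop, then the band is almost a product near each link, by the theory of Cheeger--Colding \cite{CC96}. Thus the chain gains very little by approaching the boundary. We obtain a drop of order $w^{2-2\beta}$ over a distance of order $w^{1-\beta}$, and now the width reaches zero within finite distance.

\subsection*{Outline}
Section \ref{sec:pre} collects comparison results and states an almost splitting estimate with a power rate. Section \ref{sec:chain} contains the chain argument. In Section \ref{sec:bound} we prove the two theorems and give applications, including a version in all dimensions of the radius bound in \cite{WZ21}. The almost splitting estimate is proved in Appendix \ref{sec:CC}.

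\section{Preliminaries}\label{sec:pre}

\subsection{Distance functions to the boundary}
We say that $\Delta u(x)\leq c$ \emph{in the barrier sense} if for every $\theta>0$ there is a smooth function $\varphi\geq u$ near $x$ with $\varphi(x)=u(x)$ and $\Delta\varphi(x)\leq c+\theta$. If $u$ is Lipschitz and this holds throughout an open set, then it holds there in the sense of distributions.

\begin{lemma}[cf.\ \cite{Kas82}]\label{lem:comp}
Let $X$ be a band with $\Ric\geq K$ and $H\geq h_i$ on $Y_i$. Let $x$ be an interior point and $s=d_i(x)$. Suppose that $\cB(x,s)$ is compact and that $\ell>s$ on it. Then $\lambda_i$ is defined on $[0,s)$, and in the barrier sense
\[ \Delta d_i(x)\leq-h_i-Ks . \]
If $\lambda_i$ is defined at $s$, then also $\Delta d_i(x)\leq-\lambda_i(s)$.
\end{lemma}
\begin{proof}
By compactness there is a shortest path from $x$ to $Y_i$. If it met $Y_{3-i}$ at $y$, we would have $\ell(y)=d_i(y)\leq s$. Hence it is a geodesic which meets $\partial X$ only at its endpoint, and does so orthogonally. The assertions are now the usual Laplacian comparison along this geodesic.
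\end{proof}

\begin{definition}
A point $z$ of a band is \emph{central} if $d_1(z)=d_2(z)$.
\end{definition}

\begin{lemma}\label{lem:center}
Suppose that $\cB(x,\ell(x))$ is compact, and choose $i$ with $d_i(x)\geq d_{3-i}(x)$. Then there is a central point $\hat x$ such that
\[ \ell(\hat x)\leq\ell(x),\qquad \dist(x,\hat x)=d_i(x)-d_i(\hat x). \]
\end{lemma}
\begin{proof}
Follow a shortest path from $x$ to $Y_i$. Along it $d_i$ decreases at unit speed, so $\ell$ does not increase. The function $d_i-d_{3-i}$ starts non-negative and ends negative. Let $\hat x$ be a point where it vanishes.
\end{proof}

The next lemma is what one gets from minimizing over a single point.

\begin{lemma}\label{lem:one}
Let $X$ be as in Lemma \ref{lem:comp}, let $z$ be central and put $w=\ell(z)$. Let $0<\tau\leq\frac1{100}$ and $0<\rho\leq\frac14$. Suppose that $\cB(z,2w)$ is compact and that $\ell\geq(1-\tau)w$ on it. Then Lemma \ref{lem:comp} applies to $d_1$ and $d_2$ at all points of $\cB(z,\rho w)$. Moreover, there is $x\in B(z,\rho w)$ such that
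\[ \Delta\ell(x)\leq-c\ \text{ in the barrier sense}\quad\Longrightarrow\quad c\leq\frac{4\tau}{\rho^2w}\big(n+|K|w^2\big). \]
\end{lemma}
\begin{proof}
On $\cB(z,\rho w)$ we have $w/4\leq d_i\leq3w/4$, which gives the first assertion. Let $x$ minimize
\[ \ell+\frac{2\tau}{\rho^2w}\dist(z,\cdot)^2 \]
on this ball. The function equals $w$ at $z$ and is at least $(1+\tau)w$ at distance $\rho w$ from $z$. Thus $x\in B(z,\rho w)$. Since the ball misses $\partial X$, we have $\Delta\dist(z,\cdot)^2\leq2n+2|K|w^2$ at $x$ in the barrier sense. The second derivative test finishes the proof.
\end{proof}

\subsection{Almost product regions}
From now on we fix $r=10^{-3}$. We need the almost Pythagorean theorem of Cheeger--Colding \cite{CC96} with an error that is a power of the small parameter. Since this rate is essential here, a proof is given in Appendix \ref{sec:CC}.

\begin{proposition}\label{prop:CC}
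There exist $a\in(0,1]$ and $C$, depending only on $n$, with the following property. Let $0<\sigma\leq1$. Let $B=B(o,200r)$ be a ball with compact closure in the interior of a connected Riemannian $n$-manifold, with $\Ric\geq-\sigma$ on $B$. Let $u_1,u_2$ be $1$-Lipschitz functions on $B$, and put $e=u_1+u_2$. Suppose that, with Laplacians taken in the sense of distributions,
\begin{itemize}
\item $|\nabla u_1|=1$ almost everywhere, $\Delta u_1\leq\sigma$ and $\Delta u_2\leq\sigma$;
\item $e\geq0$, $\Delta e\leq0$ and $e(o)\leq\sigma$.
\end{itemize}
Set $Q(x,y)=\dist(x,y)^2-(u_1(x)-u_1(y))^2$. If $x,x',y\in\cB(o,3r)$ and $\dist(x,x')=|u_i(x)-u_i(x')|$ for some $i\in\{1,2\}$, then
\[ |Q(x',y)-Q(x,y)|\leq C\sigma^a . \]
\end{proposition}

\section{Decreasing the width by minimizing chains}\label{sec:chain}
Let $a$ be given by Proposition \ref{prop:CC}, and put $\beta=a/24$.

\begin{proposition}\label{prop:drop}
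For every $\eps\in(0,1]$ there is $\delta_0=\delta_0(n,\eps)\in(0,1)$ with the following property. Let $X$ be a band with $\Ric\geq-1$ and $H\geq h_i$ on $Y_i$, where \eqref{eq:gap} holds. Let $z$ be central with $w=\ell(z)\leq\delta_0$, and suppose that $\cB(z,4w^{1-\beta})$ is compact. Then this ball contains a point $y$ with
\[ \ell(y)\leq w-\frac{r^2\eps}{40n}\,w^{2-2\beta}. \]
\end{proposition}

\begin{proof}
Multiply the metric by $w^{-2}$. In the new metric, which we use throughout the proof,
\[ d_1(z)=d_2(z)=\tfrac12,\qquad \Ric\geq-w^2,\qquad H\geq wh_i\ \text{ on }Y_i . \]
Define
\[ k=\lceil w^{-2\beta}\rceil,\quad \eta=\frac{\eps w}{20},\quad \tau=\frac{r^2\eps wk}{40n},\quad \kappa=\frac{2k\tau}{r^2}=\frac{\eps wk^2}{20n},\quad \sigma=w^{1/2}. \]
Since $k\leq2w^{-2\beta}$ and $\beta\leq\frac1{24}$, we may take $\delta_0$ so small that
\begin{equation}\label{eq:small}
w\leq\eps/8,\qquad 2w\leq\sigma\leq r,\qquad 3k\tau\leq\sigma,\qquad w^2k\leq1 .
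\end{equation}
The ball $\mathcal B=\cB(z,\sqrt k+2)$ is compact, because $\sqrt k+2\leq4w^{-\beta}$. It is enough to find a point of $\mathcal B$ where $\ell<1-\tau$. Assume instead that
\begin{equation}\label{eq:contra}
\ell\geq1-\tau\quad\text{on }\mathcal B .
\end{equation}
We reach a contradiction in four steps.

\medskip
\noindent{\bf Step I:} \emph{The barriers give a strictly superharmonic potential.}

\medskip
Consider the compact set
\[ \mathcal A=\big\{x\in\cB(z,\sqrt k):\ d_1(x)\leq\tfrac12+r,\ d_2(x)\leq\tfrac12+r\big\}, \]
which contains $z$, and the function
\begin{equation}\label{eq:V}
V=\ell+\eta(d_1^2+d_2^2)=\ell+\frac\eta2\ell^2+\frac\eta2(d_1-d_2)^2 .
\end{equation}
Let $o\in\mathcal A$. By \eqref{eq:contra}, $d_i(o)\geq\frac12-r-\tau$ for $i=1,2$, so $\cB(o,200r)$ misses $\partial X$. Every point $x$ of this ball has $d_i(x)<\frac34$ and $\cB(x,\frac34)\subset\mathcal B$. Thus Lemma \ref{lem:comp} applies and gives $\Delta d_i\leq-wh_i+w^2$. By \eqref{eq:gap} and \eqref{eq:small},
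\begin{equation}\label{eq:lap}
\Delta d_i\leq2w,\qquad \Delta\ell\leq-\tfrac34\eps w\qquad\text{on }B(o,200r)
\end{equation}
in the barrier sense. A smooth function touching $d_i$ from above has gradient of length at most one at the contact point. Hence $\Delta d_i^2\leq2+3w$, and
\begin{equation}\label{eq:lapV}
\Delta V\leq-\tfrac34\eps w+5\eta=-\tfrac12\eps w\qquad\text{on }\mathcal A
\end{equation}
in the barrier sense.

\medskip
\noindent{\bf Step II:} \emph{A minimizing chain has short links and almost minimal width.}

\medskip
Put $x_0=z$, and let $(x_1,\dots,x_k)\in\mathcal A^k$ minimize
\[ E(x_1,\dots,x_k)=\sum_{j=1}^kV(x_j)+\kappa\sum_{j=1}^k\dist(x_{j-1},x_j)^2 . \]
Write $l_j=\dist(x_{j-1},x_j)$. By \eqref{eq:contra} and \eqref{eq:V}, we have $V\geq V(z)-2\tau$ on $\mathcal B$. Comparison with the constant chain gives
\[ \sum_{j=1}^k\big(V(x_j)-V(z)+2\tau\big)+\kappa\sum_{j=1}^kl_j^2\leq2k\tau , \]
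and all terms on the left are non-negative. Also, $V-V(z)\geq\ell-1$ wherever $\ell\geq1$. Using the Cauchy--Schwarz inequality for the second estimate, we obtain
\begin{equation}\label{eq:chain}
\sum_{j=1}^kl_j^2\leq r^2,\qquad \dist(z,x_j)\leq r\sqrt k,\qquad \ell(x_j)\leq1+2k\tau .
\end{equation}

\medskip
\noindent{\bf Step III:} \emph{Every $x_j$ lies in the interior of $\mathcal A$.}

\medskip
By \eqref{eq:chain}, we only have to exclude that $\max\{d_1(x_m),d_2(x_m)\}=\frac12+r$ for some $m$. In that case
\[ |d_1(x_m)-d_2(x_m)|=1+2r-\ell(x_m)\geq2r-2k\tau\geq r . \]
Let $\hat x_j$ be the central points given by Lemma \ref{lem:center}, with $\hat x_0=z$. They lie in $\mathcal B$, so
\begin{equation}\label{eq:heights}
\tfrac12(1-\tau)\leq d_1(\hat x_j)=d_2(\hat x_j)\leq\tfrac12+k\tau .
\end{equation}
It follows that $\dist(x_j,\hat x_j)\leq r+\tau/2\leq2r$, and hence $\hat x_j\in\mathcal A$. By \eqref{eq:V},
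\begin{equation}\label{eq:gain}
\sum_{j=1}^kV(\hat x_j)\leq\sum_{j=1}^kV(x_j)-\frac{\eta r^2}2 .
\end{equation}

Next we estimate the new links. Fix $j\geq1$, and apply Proposition \ref{prop:CC} with
\[ o=x_j,\qquad u_1=d_1,\qquad u_2=d_2-(1-\tau). \]
Its hypotheses follow from \eqref{eq:small}, \eqref{eq:contra}, \eqref{eq:lap} and \eqref{eq:chain}. The four points $x_{j-1},x_j,\hat x_{j-1},\hat x_j$ belong to $\cB(o,3r)$. By the distance formula in Lemma \ref{lem:center}, we may move one endpoint at a time:
\[ Q(\hat x_{j-1},\hat x_j)\leq Q(x_{j-1},\hat x_j)+C\sigma^a\leq Q(x_{j-1},x_j)+2C\sigma^a\leq l_j^2+2C\sigma^a . \]
By \eqref{eq:heights}, $|u_1(\hat x_{j-1})-u_1(\hat x_j)|\leq\sigma$. Therefore, with $C'=2C+1$,
\[ \dist(\hat x_{j-1},\hat x_j)^2\leq l_j^2+C'\sigma^a . \]
Together with \eqref{eq:gain}, this shows that
\[ E(\hat x_1,\dots,\hat x_k)-E(x_1,\dots,x_k)\leq-\frac{\eta r^2}2+C'k\kappa\sigma^a=\eta\Big(-\frac{r^2}2+\frac{C'}nk^3w^{a/2}\Big). \]
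Since $k^3\leq8w^{-a/4}$, the right side is negative once $\delta_0$ is small enough. This contradicts minimality.

\medskip
\noindent{\bf Step IV:} \emph{The minimizing chain is unstable.}

\medskip
Let $\gamma_j:[0,1]\to X$ be a shortest path of constant speed from $x_{j-1}$ to $x_j$. As $l_j\leq r$, it is a geodesic in the interior of $X$, possibly constant. Transport an orthonormal basis $e_1,\dots,e_n$ of $T_zX$ in parallel along $\gamma_1,\dots,\gamma_k$. For each $\alpha\in\{1,\dots,n\}$ consider the curves
\[ \gamma_{j,\alpha}^s(t)=\exp_{\gamma_j(t)}\Big(s\,\frac{j-1+t}k\,e_\alpha\Big). \]
For fixed $\alpha$ and $s$, these form a broken path starting at $z$, with vertices $\exp_{x_j}(s\frac jke_\alpha)$. By Step III, the vertices lie in $\mathcal A$ for small $|s|$.

The energy $\mathcal E_{j,\alpha}(s)=\int_0^1|\partial_t\gamma^s_{j,\alpha}|^2\,dt$ is at least the squared distance between the endpoints, with equality at $s=0$. The curves $s\mapsto\gamma_{j,\alpha}^s(t)$ are geodesics, so the second variation formula has no boundary terms. It gives
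\[ \sum_{\alpha=1}^n\mathcal E_{j,\alpha}''(0)=\frac{2n}{k^2}-2\int_0^1\Big(\frac{j-1+t}k\Big)^2\Ric(\gamma_j',\gamma_j')\,dt\leq\frac{2n}{k^2}+2w^2l_j^2 . \]
Given $\theta>0$, use \eqref{eq:lapV} to choose smooth functions $\varphi_j$ touching $V$ from above at $x_j$, with $\Delta\varphi_j(x_j)\leq-\frac12\eps w+\theta$. For each $\alpha$, the smooth function
\[ s\longmapsto\sum_{j=1}^k\varphi_j\big(\exp_{x_j}(s\tfrac jke_\alpha)\big)+\kappa\sum_{j=1}^k\mathcal E_{j,\alpha}(s) \]
has a local minimum at $0$. We add the second derivatives over $\alpha$ and let $\theta\to0$. By \eqref{eq:small} and \eqref{eq:chain},
\[ 0\leq-\frac{\eps w}2\sum_{j=1}^k\frac{j^2}{k^2}+\kappa\Big(\frac{2n}k+2w^2r^2\Big)\leq-\frac{\eps wk}6+\frac{3n\kappa}k=\eps wk\Big(\frac3{20}-\frac16\Big)<0 . \]
Thus \eqref{eq:contra} is impossible, and the proposition follows.
\end{proof}

\section{Upper bounds for radius and mean curvature}\label{sec:bound}
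We first iterate Proposition \ref{prop:drop} until the two parts of the boundary are forced to meet.

\begin{proof}[Proof of Theorem \ref{thm:radius}]
Let $\beta$ and $\delta_0$ be as in Section \ref{sec:chain}. We claim that there is $c_1=c_1(n,\eps)>0$ with the following property. If $z$ is central, $w=\ell(z)\leq\ell(p)$ and $\cB(z,5nw^{1-\beta})$ is compact, then there is a central point $z'$ with
\begin{equation}\label{eq:step}
\dist(z,z')\leq5nw^{1-\beta},\qquad \ell(z')\leq w-c_1w^{2-2\beta}.
\end{equation}
Since $w\leq nw^{1-\beta}$, Lemma \ref{lem:center} reduces the claim to finding $y\in\cB(z,4nw^{1-\beta})$ with $\ell(y)\leq w-c_1w^{2-2\beta}$.

\medskip
\noindent\emph{Case 1: $w\leq\delta_0$.} The point $y$ is given by Proposition \ref{prop:drop}.

\medskip
\noindent\emph{Case 2: $\delta_0<w\leq n$.} Then assumption (ii) holds. Put $\tau=\eps w/(100n)$. If $\ell\geq(1-\tau)w$ on $\cB(z,2w)$, then Lemmas \ref{lem:comp} and \ref{lem:one}, with $K=0$ and $\rho=\frac14$, give $\eps\leq64n\tau/w<\eps$. Hence some $y\in\cB(z,2w)$ satisfies
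\[ \ell(y)\leq w-\frac{\eps}{100n}w^2\leq w-\frac{\eps\delta_0^{2\beta}}{100n}w^{2-2\beta}. \]
This proves the claim.

\medskip
Set $C_0=6n^2+5n/(\beta c_1)$, and suppose that $\cB(p,C_0\ell(p)^\beta)$ is compact. Start from $z_0=\hat p$, and define $z_{m+1}$ from $z_m$ by \eqref{eq:step} for as long as possible. Write $w_m=\ell(z_m)$. The concavity of $t\mapsto t^\beta$ gives
\begin{equation}\label{eq:sum}
w_m^\beta-w_{m+1}^\beta\geq\beta w_m^{\beta-1}(w_m-w_{m+1})\geq\beta c_1w_m^{1-\beta}.
\end{equation}
Since $w_m\leq\ell(p)\leq n$, it follows that
\[ \dist(p,z_m)+5nw_m^{1-\beta}\leq\ell(p)+\frac{5n}{\beta c_1}\ell(p)^\beta+5n^2\ell(p)^\beta\leq C_0\ell(p)^\beta . \]
So the ball needed for the next step is always compact, and the sequence is infinite. By \eqref{eq:sum}, $w_m\to0$. A limit point of $\{z_m\}$ then lies in $Y_1\cap Y_2=\emptyset$. Hence $\cB(p,C_0\ell(p)^\beta)$ is not compact, which proves the theorem.
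\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Recall that $D=\inf\ell$.

\medskip
\noindent\emph{Case I: $D=0$.} Suppose that $h_1+h_2>0$. After multiplying the metric by a large constant, we have $\Ric\geq-1$, and \eqref{eq:gap} holds for some $\eps\in(0,1]$. There is a point $p$ with $\ell(p)\leq\delta_0(n,\eps)$. All closed balls about $p$ are compact, contrary to Theorem \ref{thm:radius}.

\medskip
\noindent\emph{Case II: $D>0$.} Lemma \ref{lem:comp} applies at every point with $0<d_i<D$, so $\lambda_i$ is defined on $[0,D)$. For small $\tau>0$, use Lemma \ref{lem:center} to choose a central point $z$ with $(1-\tau)\ell(z)\leq D$. Lemma \ref{lem:one} with $\rho=\tau^{1/3}$ gives a point $x$ such that
\[ d_i(x)=D/2+O(\tau^{1/3}),\qquad \lambda_1(d_1(x))+\lambda_2(d_2(x))\leq O(\tau^{1/3}). \]
Letting $\tau\to0$ proves the inequality.

\medskip
If $K=0$, then $\lambda_i$ is non-decreasing by \eqref{eq:riccati}, so $h_1+h_2\leq0$. For Conjecture \ref{conj}, let $Y_1$ be the component in question and let $Y_2$ be the rest of the boundary.
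\end{proof}

We close with three applications. The first gives a rate in the mean convex case, and so sharpens the statement proved in \cite{Ge26} for Euclidean domains.

\begin{corollary}
Let $X$ be a complete band with $\Ric\geq0$ and $H\geq0$, and let $p\in Y_1$. Then
\[ \inf_{Y_1\cap B(p,R)}H=O(R^{-1-\beta})\qquad\text{as }R\to\infty . \]
\end{corollary}
\begin{proof}
Call the infimum $h$. It tends to zero by Theorem \ref{thm:main}. If $h>0$ and $R$ is large, apply Theorem \ref{thm:radius}(ii) to the open ball $B(p,R)$, with the metric multiplied by $h^2$ and with $h_1=1$, $h_2=0$. This gives $hR/2\leq C_0(h\ell(p))^\beta$. Hence $h=O(R^{-1/(1-\beta)})$, and $1/(1-\beta)\geq1+\beta$.
\end{proof}

The other two concern uniformly mean convex boundary. Part (1) below is due to Lawson \cite{Law70} for compact manifolds. For $n=3$, Wang--Zhu \cite[Theorem 2.2]{WZ21} have the bound in part (2) with an explicit constant and with $\eps=0$.

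\begin{corollary}
Let $M^n$ be a complete connected manifold with non-empty boundary, $\Ric\geq0$ and $H_{\partial M}\geq1$.
\begin{enumerate}
\item The boundary $\partial M$ is connected, and $\pi_1(\partial M)\to\pi_1(M)$ is surjective.
\item Let $\eps\in(0,1]$, and let $\Sigma$ be a properly embedded hypersurface with $\Sigma\setminus\partial\Sigma\subset\operatorname{Int}M$ and $|H_\Sigma|\leq1-\eps$. Then $\dist_M(x,\partial\Sigma)\leq C(n,\eps)$ for all $x\in\Sigma$. In particular, $\partial\Sigma\neq\emptyset$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, the universal cover of $M$ has connected boundary. This is equivalent to (1).

For (2) we cut along $\Sigma$, as in \cite{WZ21}. Suppose that $n<R<\dist_M(x,\partial\Sigma)$. A shortest path from $x$ to $\partial M$ has length at most $n-1$, since the solution of \eqref{eq:riccati} with $K=0$ and initial value $1$ blows up at time $n-1$. Let $p$ be the last point of this path on $\Sigma$. Cutting the open ball $B(x,R)$ along $\Sigma$ produces a manifold with smooth boundary, together with a proper, length preserving map onto $B(x,R)$. Let $X$ be the component containing the part of the path after $p$, and regard $p$ as the initial point of that part in $X$.

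Then $X$ is a band, with $Y_1$ coming from $\partial M$ and $Y_2$ from $\Sigma$. We may take $h_1=1$ and $h_2=\eps-1$, and we have $\ell(p)\leq n-1$. The ball $\cB_X(p,R-n)$ is a closed subset of the preimage of $\cB_M(x,R-1)$, so it is compact. Theorem \ref{thm:radius}(ii) gives $R\leq n+C_0n^\beta$.
\end{proof}

\appendix
\section{Cheeger--Colding's estimates}\label{sec:CC}
The argument below is that of Abresch--Gromoll \cite{AG90} and Cheeger--Colding \cite{CC96}, with the errors recorded. The use of a gradient flow in the last step follows \cite{CN12,KW11}.

Write $B_s=B(o,sr)$ and $v=\Vol(B_{60})$. The constants $C,c>0$ depend only on $n$. We use four standard local consequences of $\Ric\geq-1$ on $B_{200}$.
\begin{itemize}
\item (Bishop--Gromov) $\Vol B(x,\rho)\geq c\rho^nv$ for $x\in\cB_3$ and $\rho\leq r$.
\item (\cite{CY75}) A harmonic function $b$ on $B_{40}$ satisfies $|\nabla b|\leq C\operatorname{osc}b$ on $B_{30}$.
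\item (\cite[Theorem 6.33]{CC96}) There is a smooth function $\phi$ with values in $[0,1]$, supported in $B_{30}$, with $\phi=1$ on $B_{24}$ and $|\Delta\phi|\leq C$.
\item (\cite[Theorem 2.11]{CC96}) Let $\gamma_{pq}$ be a shortest geodesic from $p$ to $q$; it is unique for almost all $(p,q)\in B_{12}\times B_{12}$. For $f\geq0$,
\[ \int_{B_{12}\times B_{12}}\Big(\int_{\gamma_{pq}}f\Big)\,dp\,dq\leq Cv\int_{B_{24}}f . \]
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:CC}]
We may assume that $\sigma$ is smaller than a constant depending on $n$. The symbol $\Psi$ stands for a bound of the form $C\sigma^{a'}$ with $a'=a'(n)>0$. It changes finitely many times.

\medskip
\noindent{\bf Step I:} \emph{$e\leq C\sigma^{1/n}$ on $B_{50}$.}

\medskip
Let $q\in B_{50}$ with $m=e(q)>0$, and put $\varrho=\dist(q,\cdot)$. As $e$ is $2$-Lipschitz, $e\geq m/2$ where $\varrho\leq m/4$. If $\varrho(o)\leq m/4$, then $m\leq2\sigma$. Otherwise, consider the annulus $m/4\leq\varrho\leq100r$. There $\Delta\varrho\leq n/\varrho$, so $\varrho^{1-n}$ is subharmonic. The maximum principle gives
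\[ e\geq\frac m2\Big(\frac m4\Big)^{n-1}\big(\varrho^{1-n}-(100r)^{1-n}\big) \]
on the annulus. At $o$ this yields $\sigma\geq cm^n$.

\medskip
\noindent{\bf Step II:} \emph{There is a harmonic function $b$ on $B_{40}$ with}
\begin{equation}\label{eq:b}
|b-u_1|\leq\Psi,\qquad \int_{B_{24}}\Big(\big||\nabla b|^2-1\big|+|\nabla^2b|\Big)\leq\Psi v .
\end{equation}

\medskip
Choose a smooth domain $\Omega$ with $B_{40}\subset\Omega\Subset B_{50}$. The function $\psi=\exp(u_1(o)-u_1)$ takes values in $[\frac12,2]$ and satisfies $\Delta\psi\geq(1-\sigma)\psi\geq\frac14$. In particular $\partial\Omega\neq\emptyset$. Let $b$ be harmonic in $\Omega$ with $b=u_1$ on $\partial\Omega$. Both $u_1-b-4\sigma\psi$ and $u_2+b-4\sigma\psi$ are superharmonic, and both are at least $-8\sigma$ on $\partial\Omega$. Hence
\[ -8\sigma\leq u_1-b\leq e+8\sigma , \]
and Step I gives the first estimate.

The measure $\sigma\,d\mathrm{vol}-\Delta u_1$ is non-negative. Testing it with a Lipschitz cut-off which equals $1$ on $B_{50}$ and is supported in $B_{60}$, we find $|\Delta u_1|(\Omega)\leq Cv$. Therefore
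\[ \int_\Omega|\nabla(u_1-b)|^2=-\int_\Omega(u_1-b)\,d(\Delta u_1)\leq\Psi v . \]
Since $|\nabla b|\leq C$ on $B_{30}$ and $|\nabla u_1|=1$, we get $\int_{B_{30}}\big||\nabla b|^2-1\big|\leq\Psi v$. Bochner's formula now gives
\[ \int\phi|\nabla^2b|^2\leq\frac12\int(|\nabla b|^2-1)\Delta\phi+\sigma\int\phi|\nabla b|^2\leq\Psi v , \]
and \eqref{eq:b} follows from the Cauchy--Schwarz inequality.

\medskip
\noindent{\bf Step III:} \emph{$Q$ is almost constant along most gradient lines of $b$.}

\medskip
Put $s_0=u_1(x')-u_1(x)$, so that $|s_0|\leq6r$. Let $I$ be the closed interval between $0$ and $s_0$. For $q\in B_{12}$, let $s\mapsto q_s$ be the integral curve of $\nabla b$ with $q_0=q$. Let $I_q$ be the set of $s\in I$ such that the curve stays in $B_{12}$ between times $0$ and $s$. For $p,q\in B_{12}$ define
\[ F(p,q)=\int_{\gamma_{pq}}|\nabla^2b|+\big||\nabla b|^2(q)-1\big|,\qquad G(p,q)=\int_{I_q}F(p,q_s)\,ds . \]
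As $b$ is harmonic, the map $q\mapsto q_s$ is injective and volume preserving on its domain. So the segment inequality and \eqref{eq:b} give
\[ \int_{B_{12}\times B_{12}}G\leq C\sigma^{a_1}v^2 \]
for some $a_1=a_1(n)>0$. For the same reason, almost every pair $(p,q)$ has the property that $q_s$ is outside the cut locus of $p$ for almost every $s\in I_q$.

Let $\rho=\sigma^{a_1/(4n)}$. By averaging and Bishop--Gromov, we can choose
\[ q\in B(x,\rho),\qquad p_1\in B(x',\rho),\qquad p_2\in B(y,\rho) \]
so that both pairs $(p_j,q)$ have this property and
\[ G(p_1,q)+G(p_2,q)\leq C\sigma^{a_1}\rho^{-2n}\leq\Psi . \]
The curve $q_s$, $s\in I_q$, starts in $B_4$ and has length at most $6r+\Psi<7r$. Thus $I_q=I$. Put $q'=q_{s_0}$. Since $\frac d{ds}b(q_s)=|\nabla b|^2$, we have $|b(q')-b(q)-s_0|\leq\Psi$. Hence
\begin{equation}\label{eq:level}
|u_1(q')-u_1(x')|\leq\Psi .
\end{equation}

Let $p$ be $p_1$ or $p_2$. Write $L=\dist(p,q_s)$, and let $T$ be the unit tangent of $\gamma_{pq_s}$ at $q_s$. Taylor's formula along this geodesic gives
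\[ \big|L\langle\nabla b,T\rangle-(b(q_s)-b(p))\big|\leq L\int_{\gamma_{pq_s}}|\nabla^2b| . \]
By the first variation formula, for almost every $s\in I$,
\begin{align*}
\Big|\frac d{ds}\Big(\dist(p,q_s)^2-(b(q_s)-b(p))^2\Big)\Big|
&=2\big|L\langle\nabla b,T\rangle-(b(q_s)-b(p))|\nabla b|^2\big|\\
&\leq CF(p,q_s).
\end{align*}
We integrate over $I$, and use \eqref{eq:b} and the fact that $Q$ is Lipschitz. The result is
\begin{equation}\label{eq:Q}
|Q(x',q')-Q(x',x)|\leq\Psi,\qquad |Q(y,q')-Q(y,x)|\leq\Psi .
\end{equation}

Finally, $Q(x',x)=0$ if $i=1$, and $|Q(x',x)|\leq\Psi$ by Step I if $i=2$. So \eqref{eq:level} and the first inequality in \eqref{eq:Q} imply $\dist(x',q')\leq\Psi$. We may therefore replace $q'$ by $x'$ in the second inequality, which proves the proposition.
\end{proof}

\end{document}
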